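\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}\newcommand{\cW}{\mathcal W}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fA}{\mathfrak A}\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Tr}{\mathrm{Tr}}
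\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Frac}{\operatorname{Frac}}\newcommand{\gap}{\operatorname{gap}}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{{\overline\rho}}\newcommand{\tri}{\mathrm{tri}}
\newcommand{\tR}{\widetilde R}

\title{Geometric Serre weights of wildly ramified Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rbar$ be the mod $p$ Galois representation of a regular algebraic cuspidal representation of $\GL_n$ over a CM field which is a generic tame principal series above $p$. We assume neither that $\rbar$ is self-dual nor that it is tame at $p$. Under standard global hypotheses, we show that $\rbar$ is modular of every Serre weight whose component of the Emerton--Gee stack passes through $\rbar$. The deformation rings involved need not be domains. We prove instead that their irreducible components are joined through the trianguline variety. This rests on a local irreducibility theorem for a moduli space of triangular Fuchsian systems.
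\end{abstract}

\maketitle

\section{Introduction}

The weight in Serre's conjecture \cite{Ser} is read off from the restriction $\rhobar$ of a mod $p$ Galois representation to a decomposition group at $p$, and it is sensitive to wild ramification. For instance, a generic ordinary eigenform has a companion exactly when $\rhobar$ splits \cite{Gro}. Ash, Doud and Pollack \cite{ADP} asked for the analogous statement in the cohomology of arithmetic subgroups of $\GL_n$. For tame generic $\rhobar$, Herzig \cite{Her} proposed a combinatorial set of weights $W^?(\rhobar)$. For wild $\rhobar$ the expected answer is geometric. The irreducible components $\mathcal C_\sigma$ of the reduced Emerton--Gee stack \cite{EG} are indexed by Serre weights, and one sets
\[
W^g(\rhobar)=\{\sigma\mid \rhobar\in\mathcal C_\sigma\}.
\]
These \emph{geometric} weights should all be modular. Any further weights should come from reducible Breuil--M\'ezard cycles \cite[Conjecture 9.1.5]{MLM}.

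For definite unitary groups this is known when $\rhobar$ is tame and very generic \cite{MLM}, and the case $n=3$ is treated in \cite{Wild,BLL}. For wild $\rhobar$ of arbitrary dimension, Le, Le Hung, Levin and Morra \cite{OBW} obtained the \emph{extremal} weights, which form a subset of $W^g(\rhobar)$, assuming a potentially diagonalizable automorphic lift. For $\GL_n$ itself the relevant classes are typically torsion, and the usual change of weight arguments do not apply to them. There Le and Le Hung \cite{LLH} proved Herzig's conjecture for tame and very generic $\rhobar$. The arguments in the tame case use that certain deformation rings are domains. The failure of this property for wild $\rhobar$ is the first obstacle named in the introduction of \cite{OBW}. This paper gets around it for principal series types.

\subsection{Results}

Let $F$ be a CM field with maximal totally real subfield $F^+$. Assume that $p$ is unramified in $F$ and splits in an imaginary quadratic subfield. Assume also that for each place $\fp\mid p$ of $F^+$ there is another place $\fp'\mid p$ with $[F^+_\fp:\Q_p]+[F^+_{\fp'}:\Q_p]<\frac12[F^+:\Q]$. This last condition serves only to apply \cite{Hev}. It holds if $p$ splits completely and $[F:\Q]\ge 10$.

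We say that $\rbar:G_F\to\GL_n(\overline\F_p)$ satisfies the \emph{Taylor--Wiles hypotheses} if, in the terminology of \cite{ACC}, it is absolutely irreducible and decomposed generic, $\rbar(G_{F(\zeta_p)})$ is enormous, and $\rbar(G_F\smallsetminus G_{F(\zeta_p)})$ contains a scalar. Let $\rbar_p$ be the collection of its restrictions at the places above $p$. Let $W(\rbar)$ be the set of Serre weights of $\GL_n(\cO_F/p)$ in which $\rbar$ occurs, in some degree, in the cohomology of $\GL_{n/F}$ at a level prime to $p$.

\begin{thm}[``Modularity of geometric weights'']\label{main}
For every $n$, every degree $[F:\Q]$ and every $h$ there is an integer $N$ with the following property. Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb A_F)$ whose weight has entries bounded by $h$. Suppose that each component of $\Pi$ above $p$ is a tamely ramified principal series with $N$-generic inertial type, and that the mod $p$ Galois representation $\rbar$ of $\Pi$ satisfies the Taylor--Wiles hypotheses. Then
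\[
W^g(\rbar_p)\subset W(\rbar).
\]
\end{thm}

\begin{cor}[``Tameness criterion'']\label{tame}
In the setting of Theorem \ref{main}, let $\sigma,\sigma'$ be extremal weights of $\rbar_p^{\,\mathrm{ss}}$ which differ by the longest Weyl group element. Then $\rbar_p$ is tame if and only if $\sigma,\sigma'\in W(\rbar)$.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item We assume no vanishing conjecture for torsion cohomology, no potential diagonalizability, and nothing about $\Pi$ away from $p$. Genericity is distance from alcove walls, rather than the polynomial condition of \cite{MLM,LLH}.
\item The theorem falls short of the full conjecture, since it does not decide which non-geometric weights are modular. The constant $N$ comes from a compactness argument and is not explicit. Like \cite{LLH} we need a lift to characteristic zero, and ours must have principal series type.
\end{enumerate}
\end{rmk}

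The main ingredient is local. An irreducible component $Y$ of a crystabelline deformation space, together with a refinement, determines an irreducible component of the trianguline variety. Call two such $Y$ \emph{linked} if one can pass from one to the other along components of the trianguline variety, changing refinement on the way (Definition \ref{linked}).

\begin{thm}[Theorem \ref{local}]\label{introlocal}
Let $K/\Q_p$ be unramified and let $\rhobar:G_K\to\GL_n(\overline\F_p)$ be continuous. Consider tame principal series types which are sufficiently generic and at bounded distance from one another, with bounded regular Hodge--Tate weights. All irreducible components of the corresponding deformation spaces of $\rhobar$ are linked.
\end{thm}

The Euler characteristic of a patched complex has the same multiplicity on linked components. So if it is nonzero on one of these components, the complex is supported on all of them.

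\subsection{Geometric methods: letting the Hodge--Tate weights vary}

The local models of \cite{MLM} can be viewed as degenerations of spaces of Fuchsian systems with an apparent singularity, whose exponents are the Hodge--Tate weights. They can have several branches at a wild point. We let the exponents vary and ask only that the monodromy be triangular. The resulting space has one branch at every point (Theorem \ref{irred}). To see this we write it as the zero locus of a logarithmic $1$-form over a zastava space. Vanishing theorems of Steenbrink and Saito make it the support of a Cohen--Macaulay sheaf, and the Riemann--Hilbert map shows that it is regular in codimension one.

This model only approximates the trianguline variety. We compare the two through traces of $U_p$ on a patched module for a definite unitary group, in an ultraproduct where the approximation becomes exact.

Several of the ideas have precedents. Theorem \ref{irred} is an affine analogue of the normality theorem of Breuil--Hellmann--Schraen \cite{BHS2}, which rests on work of Bezrukavnikov--Riche \cite{BR}. The description of triangular systems by critical point equations is familiar from the Bethe ansatz \cite{Fre}. Euler characteristics on eigenvarieties are due to Urban \cite{Urb}, and changing refinements is the mechanism of the infinite fern \cite{GM}. For $\GL_2(\Q_p)$, much stronger irreducibility statements follow from the ghost conjecture \cite{LTXZ}.

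\subsection{Overview}

In \S\ref{s2} we study triangular Fuchsian systems in characteristic zero. In \S\ref{s3} we show that Euler multiplicities are constant along the trianguline variety. Theorem \ref{introlocal} is proved in \S\ref{s4}, and the global results in \S\ref{s5}.

\subsection{Notation}

We use the normalizations of \cite{OBW,MLM}. The coefficient ring $\cO$ is finite over $\Z_p$ with residue field $\F$ and uniformizer $\varpi$. Valuations are normalized by $\operatorname{val}(p)=1$. Components of rigid spaces are geometric irreducible components. We put $d=n(n-1)/2$, and $a_{\le i}=a_1+\dots+a_i$ for an $n$-tuple $a$.

Let $K$ be a product of unramified extensions of $\Q_p$, of total degree $f$, with set of embeddings $\cJ$. Put $\mathbb X=(\Z^n)^\cJ$, with the sup norm $|\cdot|$, and $\eta=(n-1,\dots,0)_j$. For $\mu\in\mathbb X$ let $\tau_\mu$ be the tame inertial type $\bigoplus_i\prod_j\omega_j^{\mu_{j,i}}$, formed on each factor of $K$. We call $\mu$ and $\tau_\mu$ \emph{$N$-generic} if $N<|\mu_{j,i}-\mu_{j,i'}|<p-N$ for all $j$ and all $i\neq i'$.

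A \emph{type} is a pair $V=(\lambda,\mu)$ such that $\lambda-\eta$ is dominant and the characters of $\tau_\mu$ are distinct on each factor. We also write $V$ for the representation $W(\lambda-\eta)\otimes\sigma(\tau_\mu)$ of $\GL_n(\cO_K)$. We put $\gap(\lambda)=\min(\lambda_{j,i}-\lambda_{j,i+1})$. Given $\rhobar$, let $R$ be its framed deformation ring. Let $R^V$ be the potentially crystalline quotient of weight $\lambda$ and inertial type $\tau_\mu$, which has relative dimension $n^2+fd$ if nonzero. A \emph{component of $V$} is a component of the generic fibre of $R^V$.

\section{Triangular Fuchsian systems}\label{s2}

\subsection{The moduli space}

Schemes in this section are defined over $\Q$. Fix integers $\nu_1,\dots,\nu_{n-1}\ge0$, put $\nu_n=0$, and fix $u\in S_n$.

Let $\cB$ be the affine space with coordinates $(\pi,\kappa,t)\in\mathbb A^1\times\mathbb A^n\times\mathbb A^n$, localized at all $\kappa_i-\kappa_{i'}-k$ with $i\ne i'$ and $k\in\Z$. Let $\Fl$ be the flag variety. Let $\cM\to\cB$ classify pairs $(\cF,\Theta)$, where $\cF\in\Fl$ and $\Theta$ is a matrix which preserves $\cF$ and acts on $\cF_{u(i)}/\cF_{u(i)-1}$ by $t_i$. Viewing $\kappa$ as a diagonal matrix, we attach to such a point the system
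\begin{equation}\label{sys}
v(v-\pi)\,y'=(v\kappa+\Theta)\,y .
\end{equation}
It has a unique fundamental solution of the form $(1+O(1/v))v^\kappa$.

The \emph{zastava space} $Z$ classifies tuples $P=(P_1,\dots,P_n)$ satisfying the Pl\"ucker relations, where $P_i$ is a polynomial in $v$ with values in $\wedge^i\Q^n$, of degree $\nu_i$ and with leading coefficient $e_1\wedge\dots\wedge e_i$. The open subset $Z^\circ$ on which no $P_i$ has a zero is the space of based maps $\mathbb P^1\to\Fl$ of degree $\nu$. Define $\cP=\cP_{\nu,u}\subset\cM\times Z$ by
\begin{equation}\label{plu}
v(v-\pi)P_i'+\big((\kappa_{\le i}-\nu_i)v+t_{\le i}\big)P_i-(v\kappa+\Theta)P_i=0\qquad(1\le i\le n).
\end{equation}
Near $v=\infty$, the flag defined by $P$ is then the one spanned by the columns of the fundamental solution. So $\Theta$ determines $P$, and $\cP\to\cM$ is a monomorphism.

Let $U\subset Z^\circ\times\Fl$ be the locus where $P(0)$ and $\cF$ are in relative position $u$, meaning that the $i$th graded piece of $P(0)$ is identified with the $u(i)$th graded piece of $\cF$. Let $\cP^\circ$ be the part of $\cP$ over $U$, and let $\cT$ be its closure.

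\begin{lemma}\label{open}
The map $\cP^\circ\to\cB$ is smooth of relative dimension $d$. The fibres of $\cP\to\cB$ have dimension at most $d$.
\end{lemma}

\begin{proof}
A point of $\cP^\circ$ consists of a trivial bundle $\mathcal E$ on $\mathbb P^1$ framed at $\infty$, a flag of subbundles of degrees $-\nu_i$ which is standard at $\infty$, a flag $\cF$ in position $u$ at $0$, and an operator $\nabla:\mathcal E\to\mathcal E(\infty)$ over $v(v-\pi)\partial_v$ preserving both flags. The polar part of $\nabla$ at $\infty$ and its action on the graded line bundles are prescribed.

Triviality of $\mathcal E$ is an open condition. So deformations are controlled by the complex $\operatorname{ad}\nabla:\mathfrak n(-\infty)\to\mathfrak n$, where $\mathfrak n$ is the rank $d$ bundle of strictly triangular endomorphisms preserving $\cF$ at $0$. This bundle is filtered by line bundles whose exponents at $\infty$ are congruent modulo $\Z$ to differences $\kappa_i-\kappa_{i'}$. Neither these nor their duals have a nonzero rational horizontal section. Hence $H^0=H^2=0$ and $\dim H^1=d$.

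At a point of $\cP$, equation \eqref{plu} shows that $P_i$ can vanish only at $0$ and $\pi$. Write
\begin{equation}\label{defect}
P_i=v^{\gamma_i}(v-\pi)^{\gamma_i'}\widehat P_i
\end{equation}
with $\widehat P_i$ nowhere zero. Replacing $P$ by $\widehat P$ gives a point of some $\cP^\circ_{\nu-\gamma-\gamma',u'}$ over $(\pi,\kappa,\hat t)$, where $\hat t_{\le i}=t_{\le i}-\pi\gamma_i$. There are finitely many choices of $\gamma,\gamma',u'$.
\end{proof}

\subsection{A Cohen--Macaulay sheaf}

We recall some facts from \cite{FKMM,BDF,FKRD}. The variety $Z^\circ$ is smooth, affine and symplectic. Let $b$ be a linear form on $\wedge^j\C^n$ and let $v_0\in\C$. Up to a fixed sign, the Hamiltonian vector field of $c=b(P_j(v_0))$ is
\begin{equation}\label{ham}
P_i(v)\longmapsto\frac{\zeta-\min(i,j)\,c}{v-v_0}\,P_i(v),\qquad
\zeta=\sum_{k,l}b\big(E_{lk}P_j(v_0)\big)E_{kl}.
\end{equation}
Let $Q_i$ and $Q_i^-$ be the coefficients of $e_1\wedge\dots\wedge e_i$ and $e_1\wedge\dots\wedge e_{i-1}\wedge e_{i+1}$ in $P_i$. For a root $x$ of $Q_i$ put $y_x=Q_i^-(x)/Q_{i+1}(x)$. Generically, the symplectic form is $\pm\sum_x dx\wedge d\log y_x$.

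\begin{prop}\label{cm}
\begin{enumerate}
\item The scheme $\cT$ is the support of a coherent sheaf which is flat over $\cB$ with Cohen--Macaulay fibres of pure dimension $d$.
\item We have $\cT=\cP^\circ$ over any point of $\cB$ where $\pi=0$ and the $t_i$ are linearly independent over $\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline U$ be the closure of $U$ in $Z\times\Fl$ and put $m=\dim U$. Let $q:\widetilde U\to\overline U$ be a functorial log resolution which is an isomorphism over $U$, with boundary divisor $D$.

\emph{Step 1: a logarithmic form.} Consider the vector field
\[
\mathsf v:\ P_i\longmapsto(v-\pi)P_i'+(\kappa_{\le i}-\nu_i-\kappa)P_i
\]
on $Z^\circ$. Let $\psi_1$ be the $1$-form whose value on the field \eqref{ham} is $\mathsf v(c)$. For a root $x$ of $Q_i$ we have $\mathsf v(x)=\pi-x$ and $\mathsf v(\log y_x)=\kappa_i-\kappa_{i+1}+\nu_{i+1}-\nu_i$. Therefore
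\begin{equation}\label{psi}
\psi_1=\pm\sum_i\sum_{Q_i(x)=0}\Big((x-\pi)\,d\log y_x+(\kappa_i-\kappa_{i+1}+\nu_{i+1}-\nu_i)\,dx\Big).
\end{equation}
The roots $x$ are integral over $\cO(Z)$. Having a logarithmic pole can be tested after a finite extension of discrete valuation rings. So $\psi_1$ has logarithmic poles along $D$.

On $U$, the vectors $P_i(0)$ trivialize the graded pieces of $\cF$. This lifts $U\to\Fl$ to the basic affine space, which is a torus torsor over $\Fl$. The matrix $\Theta$ is a torus-invariant covector on that torsor. Let $\psi_2$ be its pullback. Explicitly, suppose that a tangent vector moves $(P(0),\cF)$ by a matrix $\zeta'$ and also scales $P_i(0)$ by $s_{\le i}$. Then $\psi_2$ takes the value $\operatorname{tr}(\Theta\zeta')+\sum t_is_i$ on it. Locally on $\widetilde U$, the form $\psi_2$ is a regular form plus a combination of logarithmic differentials of units on $U$.

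Thus $\psi=\psi_1+\psi_2$ is a section of the pullback of $\Omega^1_{\widetilde U}(\log D)$ to $\widetilde U\times_{\Fl}\cM$.

\emph{Step 2: its zeros.} For $v_0\neq0$, extend \eqref{ham} to a vector field $H$ on $Z\times\Fl$ by letting $-\zeta/v_0$ act on $\cF$. It preserves the relative position at $0$ and the zeros of the $P_i$ other than $v_0$. By continuity in $v_0$ it is tangent to $\overline U$ and to $\overline U\smallsetminus U$. So it lifts to a logarithmic vector field on $\widetilde U$. We have
\[
\psi_2(H)=v_0^{-1}\,b\big((t_{\le j}-\Theta)P_j(v_0)\big).
\]
Hence $v_0\psi(H)$ is $b$ applied to the left side of \eqref{plu}, for $i=j$ and $v=v_0$. So the zero locus of $\psi$ maps into $\cP$.

The fields $H$ span the tangent spaces of $U$. Indeed, their projections span those of $Z^\circ$. Their residues at $v_0=0$ fix $P$, and move $\cF$ by arbitrary elements of the nilradical attached to $P(0)$. So over $U$ the zero locus of $\psi$ is exactly $\cP^\circ$.

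The field $P_i\mapsto vP_i'-\nu_iP_i$, fixing $\cF$, also lifts to a logarithmic field. Evaluating $\psi$ on it with \eqref{psi}, we find that every zero of $\psi$ satisfies
\begin{equation}\label{euler}
\sum_i\nu_i(t_i-t_{i+1})=\mp\sum_i\sum_{Q_i(x)=0}\big((\kappa_i-\kappa_{i+1})x+\pi(\nu_{i+1}-\nu_i)\big).
\end{equation}

\emph{Step 3: vanishing.} The inclusion $U\subset\overline U$ is affine, because $Z^\circ$ is affine and the $\GL_n$-orbits in $\Fl\times\Fl$ are affinely embedded. So both extensions of $\Q_U[m]$ to $\overline U$ are perverse. By \cite{Sai}, the graded de Rham complexes of the corresponding mixed Hodge modules lie in degrees $\le0$. That is,
\begin{equation}\label{van}
R^kq_*\Omega^l(\log D)=0=R^kq_*\Omega^l(\log D)(-D)\qquad(k+l>m).
\end{equation}
The second equality is Steenbrink's theorem \cite{Ste}.

Place the Koszul complex $(\Omega^\bullet(\log D),\wedge\psi)$ in degrees $[-m,0]$. Let $\cK$ be its derived pushforward to $\overline U\times_{\Fl}\cM$. The map $\cM\to\Fl$ is essentially smooth of relative dimension $r=\dim\cB+d$. So the Grothendieck dual of $\cK$ is the pushforward of $(\Omega^\bullet(\log D)(-D),\wedge\psi)[r]$. By \eqref{van}, $\cK$ lies in degrees $\le0$ and its dual lies in degrees $\le-r$.

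The support of $\cK$ lies in $\cP$, so it has dimension at most $r$ by Lemma \ref{open}. It follows that $\cK$ is a Cohen--Macaulay sheaf of pure dimension $r$. Its support has fibres of dimension at most $d$ over the regular scheme $\cB$. Hence $\cK$ is flat over $\cB$, with Cohen--Macaulay fibres of pure dimension $d$.

\emph{Step 4: the support.} The support of $\cK$ contains $\cP^\circ$. Take a point of it over the generic point of $\cB$, or over a point as in (2). Write it as in \eqref{defect}, with $\gamma=0$ if $\pi=0$. The tuple $\hat t$ is a permutation of $t$, which forces $\gamma=0$ and $u'=u$. Equation \eqref{euler} holds for both $P$ and $\widehat P$. Subtracting, we see that $\sum\gamma_i'(t_i-t_{i+1})$ equals $\pi$ times an affine function of $\kappa$. Hence $\gamma'=0$, and the point lies in $\cP^\circ$. Every component of the support dominates $\cB$, so the support is $\cT$.
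\end{proof}

\subsection{Local irreducibility}

Where $\pi\ne0$, put $a=-t/\pi$ and define $\ell$ by $\ell_{\le i}=\kappa_{\le i}-a_{\le i}-\nu_i$. Equation \eqref{plu} says that $v^{a_{\le i}}(v-\pi)^{\ell_{\le i}}P_i$ is horizontal. So on $\cP^\circ$, and hence on $\cT$, the exponents of \eqref{sys} at $0$ and at $\pi$ are $a$ and $\ell$. A \emph{resonance} is a relation $a_i-a_{i'}\in\Z$ or $\ell_i-\ell_{i'}\in\Z$ with $i<i'$.

\begin{lemma}\label{r1}
Let $\mathsf b\in\cB(\C)$ have $\pi\neq0$ and at most one resonance. Then $\cT\to\cB$ is smooth at the generic points of the fibre $\cT_{\mathsf b}$.
\end{lemma}

\begin{proof}
In the basis given by the fundamental solution, the monodromy around $0$ is upper triangular with diagonal $\exp(2\pi\sqrt{-1}\,a)$, where for once $\pi$ is the real number. Over a neighbourhood of $\mathsf b$, its off-diagonal entries define a holomorphic map $\mathsf m:\cT\to\cB\times\C^d$. Source and target are reduced and have the same pure dimension.

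The point $\mathsf m(x)$ determines the meromorphic connection. To recover $x$ we need a stable lattice at $v=\pi$ and a chain of stable lattices at $v=0$, with prescribed exponents. If there is no resonance these are unique, and $x\in\cP^\circ$.

Suppose there is one resonance. The local monodromy concerned has a two-dimensional generalized eigenspace $E$. The lattice data amount to a monodromy-stable line $L\subset E$, except that there is no choice when $\ell_i=\ell_{i'}$. The flag of solutions cuts out a line $L_0\subset E$. The invariants $(\gamma,\gamma',u')$ of \eqref{defect} take one value when $L=L_0$ and another when $L\neq L_0$. One of the two values is that of $\cP^\circ$.

Let $x\in\cT_{\mathsf b}\smallsetminus\cP^\circ$. Since $x$ is a limit of points of $\cP^\circ$, semicontinuity of degrees and of relative position shows that $L=L_0$ at $x$.

If the monodromy on $E$ is scalar, then moving $L$ gives a curve in $\cP^\circ_{\mathsf b}$ which tends to $x$ and is contracted by $\mathsf m$. Distinct such $x$ give disjoint curves. So these $x$ form a set of dimension less than $d$, which contains no generic point of $\cT_{\mathsf b}$.

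Otherwise $x$ is the only point in its fibre of $\mathsf m$, so $\mathsf m$ is finite near $x$. It is injective over the dense nonresonant locus and its target is smooth. Hence it is an isomorphism near $x$. Lemma \ref{open} handles the points of $\cP^\circ$.
\end{proof}

Let $\mathsf O$ be a complete discrete valuation ring of residue characteristic zero, and let $\pi$ be a nonzero element of its maximal ideal. Put $\Lambda=\mathsf O[\![T_{j,i}]\!]$, where $j\in\cJ$ and $1\le i\le n$. For each $j$ fix $\nu_j$, $u_j$, and a tuple $\kappa_j\in\Lambda^n$ no two of whose entries differ by an integer modulo $\fm_\Lambda$. Define $t_j$ by
\begin{equation}\label{tT}
t_{j,\le i}=T_{j,\le i}-\pi(\kappa_{j,\le i}-\nu_{j,i}).
\end{equation}
This gives maps $\Spec\Lambda\to\cB$. Pull back the schemes $\cP_{\nu_j,u_j}$ and take their product over $\Lambda$. Let $\mathcal Q$ be the closed subscheme on which each $\Theta_j+\pi\kappa_j$ has the characteristic polynomial of $\operatorname{diag}(T_j)$.

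\begin{thm}\label{irred}
Let $S$ be the completed local ring of $\mathcal Q$ at a closed point of the closed fibre. Then $\dim S/\fm_\Lambda S\le fd$, and $S\otimes_\Lambda\Frac\Lambda$ is zero or a domain.
\end{thm}

\begin{proof}
The first claim follows from Lemma \ref{open}. Let $\cT_\Lambda\subset\mathcal Q$ be the product of the pullbacks of the $\cT_{\nu_j,u_j}$. Over $\Frac\Lambda$, the eigenvalues of $\Theta_j$ and $\Theta_j+\pi\kappa_j$ force $\gamma=\gamma'=0$ and $u'=u_j$. So $\mathcal Q$ and $\cT_\Lambda$ have the same smooth generic fibre. By excellence, it suffices to show that a completed local ring $S'$ of $\cT_\Lambda$ has a unique minimal prime.

By Proposition \ref{cm}, $S'$ has a Cohen--Macaulay module with full support which is flat over $\Lambda$. By Hartshorne's connectedness theorem, $\Spec S'$ is connected in codimension one. It remains to show that $S'$ is regular at its primes of height one. By flatness, such a prime either lies over the generic point of $\Lambda$, where we have smoothness, or is generic in the fibre over a height one prime $\mathfrak q\subset\Lambda$.

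If $\pi\in\mathfrak q$, then Proposition \ref{cm}(2) and Lemma \ref{open} show that $\cT_\Lambda$ is smooth over $\Lambda$ there. Suppose $\pi\notin\mathfrak q$. A resonance at $j$ is an equation $T_{j,i}-T_{j,i'}=\pi c$, with $c\in\Z$ or $c\in\kappa_{j,i}-\kappa_{j,i'}+\Z$. Such an equation generates a prime ideal, so it generates $\mathfrak q$ if it lies in $\mathfrak q$. Reducing modulo $\fm_{\mathsf O}$ shows that two such equations in $\mathfrak q$ involve the same pair $(i,i')$. If they were distinct, their difference would be $\pi$ times a unit. So there is at most one resonance for each $j$, and Lemma \ref{r1} applies.
\end{proof}

\section{Euler multiplicities and the trianguline variety}\label{s3}

Throughout, $p>n+1$. We write $\Gamma=\GL_n(K)$ and $\Gamma_0=\GL_n(\cO_K)$. Then $\Gamma_0$ has no $p$-torsion.

\subsection{Linked components}

Let $X_\tri$ be the trianguline variety of $\rhobar$ \cite[\S2.2]{BHS1}, and let $\cW$ be the space of characters of $(\cO_K^\times)^n$. The pairs $(\rho,\delta)$ with $\rho$ trianguline of regular parameter $\delta$ form a dense Zariski open subset of $X_\tri$. It is smooth over $\cW$ of relative dimension $n^2+fd$.

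Let $V=(\lambda,\mu)$ be a type. A \emph{refinement} $w$ is an ordering of the characters of $\tau_\mu$. It attaches to each point $\rho$ of $R^V[1/p]$ a regular parameter $\delta$. The restriction of $\delta$ to $(\cO_K^\times)^n$ is the algebraic character $\lambda$ times the Teichm\"uller lift of $w^{-1}\mu$. In particular, the component of $\cW$ containing it depends only on $w$ and $\mu+w\lambda$.

Each component $Y$ of $V$ is smooth over the moduli of filtered $\varphi$-modules \cite{Kis}. So the refinement is noncritical at a general point of $Y$, and there $\rho$ is trianguline of parameter $\delta$. Hence $Y$ lies in a unique component $X(Y,w)$ of $X_\tri$.

\begin{defn}\label{linked}
Two components of types are \emph{linked} if they are equivalent under the equivalence relation generated by: $Y\sim Y'$ if $X(Y,w)=X(Y',w')$ for some $w,w'$.
\end{defn}

\subsection{Virtual patched modules}\label{virt}

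Let $R^p$ be a reduced, flat, equidimensional complete local Noetherian $\cO$-algebra, with rigid generic fibre $\fX^p$. Put $R_\infty=R\widehat\otimes R^p$. Let $A\to R_\infty$ be a local map from a power series ring over $\cO$ of dimension $\dim R^p+n^2+fd$, with rigid generic fibre $\fA$.

Let $M=\sum_e\pm[M_e]$ be a finite formal sum of $R_\infty[\Gamma]$-modules which are finitely generated over $A[\![\Gamma_0]\!]$. For a type $V$, the modules $\operatorname{Tor}_k^{\cO[\![\Gamma_0]\!]}(M_e,V)$ are finite over $A[1/p]$. They carry actions of $R_\infty$ and of the Hecke algebra $\mathcal H(V)$. Take the alternating sum, over $e$ and $k$, of their lengths at the points above the generic point of $A$. This is a cycle $Z(V)$ on $\Spec R_\infty[1/p]\otimes\mathcal H(V)$.

\begin{defn}
We call $M$ a \emph{virtual patched module} if, for every type $V$, the cycle $Z(V)$ is supported on $\Spec(R^V\widehat\otimes R^p)[1/p]$, embedded by the local Langlands map $\mathcal H(V)\to R^V[1/p]$ of \cite[\S4]{CEGGPS}. We then write
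\[
Z(V)=\sum r(Y,Y^p)\,[Y\times Y^p],
\]
where $Y$ runs over the components of $V$ and $Y^p$ over those of $\fX^p$.
\end{defn}

We apply the construction of overconvergent homology \cite{Urb,Han}, with a finite projective resolution of $M_e$ over $A[\![\Gamma_0]\!]$ in place of a Borel--Serre complex. Tensor the resolution, over the Iwahori subgroup, with the analytic principal series over affinoids of $\fA\times\cW$. This gives complexes of Banach modules. The ring $R_\infty$ and the Atkin--Lehner operators act on them up to homotopy, and $U_p$ is compact of norm at most one. We write $\alpha$ for its eigenvalue, and call $\operatorname{val}(\alpha)$ the \emph{slope}.

Locally on $\fA\times\cW$, the parts of bounded slope are perfect complexes. Their homology glues to coherent sheaves on the product of the generic fibre of $R_\infty$ with the space of characters of $(K^\times)^n$. We normalize these characters as in \cite[\S3]{BHS1}, so that they match trianguline parameters.

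\begin{prop}\label{const}
For a virtual patched module, $r(Y,Y^p)$ is the multiplicity of $X(Y,w)\times Y^p$ in the alternating sum of these sheaves, for any refinement $w$. In particular $r(Y,Y^p)=r(Y',Y^p)$ if $Y$ and $Y'$ are linked.
\end{prop}

\begin{proof}
Let $\sum r(\mathcal Z)[\mathcal Z]$ be the alternating sum of the cycles of the sheaves in dimension $\dim(\fA\times\cW)$. For a point $x$, let $\chi(x)$ be the Euler characteristic of the generalized $x$-eigenspace in the fibres of the complexes, summed over $e$ with signs. Over the completed local ring of $\fA\times\cW$ the $x$-part is a perfect complex, whose Euler characteristic can be computed at the generic point. Thus
\begin{equation}\label{chi}
\chi(x)=\sum_{\mathcal Z\ni x}r(\mathcal Z)\deg_x(\mathcal Z/\fA\times\cW).
\end{equation}

Suppose that the weight of $x$ comes from a refined type $V=(\lambda,\mu)$. The locally analytic BGG resolution \cite{Jon}, \cite[\S3]{Urb} gives
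\begin{equation}\label{bgg}
\sum_{Y\times Y^p\ni x}r(Y,Y^p)\deg_x(Y\times Y^p/\fA)=\sum_{s\in S_n^\cJ}\operatorname{sgn}(s)\,\chi(s\cdot x).
\end{equation}
Here $s\cdot x$ has the same Galois representation as $x$, and its parameter is twisted by the algebraic character which permutes the weights by $s$. For $s\ne1$ this lowers the slope by at least $\gap(\lambda)$. So only $s=1$ contributes when $x$ has slope less than $\gap(\lambda)$.

Let $r(\mathcal Z)\neq0$. The weights coming from refined types meet every component of $\cW$, are Zariski dense, and accumulate at one another with arbitrarily large gap. So $\mathcal Z$ has a Zariski dense set of points of such a weight, of slope less than the gap, and lying on no other component. By \eqref{chi} and \eqref{bgg}, each of these lies on some $Y\times Y^p$. Hence $\mathcal Z\subset X_\tri\times\fX^p$, and by dimension $\mathcal Z$ is a component.

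Now let $x$ be a general point of $Y\times Y^p$, with image $(\rho,\delta)$ in $X_\tri$. We claim that $s\cdot x\notin X_\tri\times\fX^p$ for $s\ne1$. Let $\delta'$ be its parameter. Otherwise, semicontinuity of cohomology \cite{KPX} would give a nonzero map $\mathcal R(\delta_1'\cdots\delta_i')\to\wedge^iD_{\mathrm{rig}}(\rho)$ for every $i$. As the Frobenius eigenvalues of $\rho$ are general, this map would land in the saturated line $\mathcal R(\delta_1\cdots\delta_i)$. For some $i$ the source is a strictly larger lattice in $\mathcal R(\delta_1\cdots\delta_i)[1/t]$, and no such map exists.

So the right side of \eqref{bgg} is $\chi(x)$. Near $(\rho,\delta)$, the space $X_\tri$ is smooth over $\cW$ with fibre $Y$. Hence each of \eqref{chi} and \eqref{bgg} has at most one term, and the local degrees agree.
\end{proof}

\subsection{An auxiliary module}\label{aux}

Let $K$ be a field and let $\rhobar$ be sufficiently generic. By \cite[Theorems 3.8.2 and 4.1.1]{OBW}, $\rhobar$ has a potentially diagonalizable lift in a formally smooth potentially crystalline deformation ring. Use this ring at the auxiliary places above $p$ in the construction of \cite[\S2]{CEGGPS}.

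This gives a nonzero patched module $M^{\mathrm u}$ for a definite unitary group, for which $R^p$ is a power series ring. It is projective over $\cO[\![\Gamma_0]\!]$. For a lattice $L$ in a type $V$, the module $M^{\mathrm u}(L)$ is zero or maximal Cohen--Macaulay over $R^V\widehat\otimes R^p$. It has rank at most one on each component, and $\mathcal H(V)$ acts through local Langlands \cite[Lemma 4.18, Theorem 4.19]{CEGGPS}. Its Serre weights lie in $W^?(\rhobar^{\mathrm{ss}})$ by \cite{LLL}.

\section{Linking components of deformation rings}\label{s4}

In this section $K$ is a field.

\subsection{The main result on deformation rings}

\begin{thm}\label{local}
Given $n,f,h$, there is an integer $N$ with the following property. Let $V=(\lambda,\mu)$ and $V'=(\lambda',\mu')$ be types such that $\mu$ is $N$-generic and $|\lambda|,|\lambda'|,|\mu-\mu'|\le h$. Then, for any $\rhobar$, every component of $V$ is linked to every component of $V'$.
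\end{thm}

We first record a combinatorial fact. In the notation of \cite[Proposition 2.4.1]{OBW}, a constituent of $\overline\sigma(\tau)$ is \emph{outer} if it corresponds to a pair $(\widetilde w,\widetilde w_h\widetilde w)$.

\begin{lemma}\label{outer}
There is a constant $c=c(n,h)$ with the following property. Suppose that $R^{(\lambda,\mu)}\ne0$, that $|\lambda|\le h$, and that $\mu$ is sufficiently generic in terms of $n$ and $h$. Then each $\sigma\in W^?(\rhobar^{\mathrm{ss}})$ is an outer constituent of $\overline\sigma(\tau_{\mu'})$ for some $\mu'$ with $|\mu'-\mu|\le c$.
\end{lemma}

\begin{proof}
Sorting the entries of $\mu$ gives a presentation $\widetilde w(\tau_\mu)=t_{\mu^+}s$. By \cite[\S5.5]{MLM} and \cite[Proposition 2.4.2]{OBW}, we have $\sigma=F_{(\widetilde w,\omega)}$ with $\omega-\mu^+$ bounded. For any $w\in S_n^\cJ$, the weight $\sigma$ is outer for the type presented by $t_\omega w\widetilde w_h\widetilde w$. Choose $w$ so that this element has image $s$ in the Weyl group.
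\end{proof}

Suppose that Theorem \ref{local} is false. Take a sequence of counterexamples with $N\to\infty$, so that also $p\to\infty$, and fix a nonprincipal ultrafilter. We suppress the index. Assertions are meant for almost all indices, and \emph{bounded} means bounded independently of the index. A \emph{nearby} type is one whose weight is bounded and whose second entry is at bounded distance from the given $\mu$. We will show that all components of nearby types are linked.

We take $\cO=W(\F)$, and later allow extensions of bounded degree. For a sequence of complete local $\cO$-algebras $B$ of bounded embedding dimension, let $B_\sharp$ be the inverse limit over $k$ of the ultraproducts of the rings $B/\fm^k$. This is the cataproduct of \cite{Sch}. The ring $\cO_\sharp$ is a complete discrete valuation ring whose residue field is uncountable of characteristic zero, and $\cO[\![x]\!]_\sharp=\cO_\sharp[\![x]\!]$. We put $\pi=-p$.

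\subsection{Comparison with Fuchsian systems}\label{comp}

We recall two facts from \cite[\S\S5.1--5.4 and 7.1]{MLM}, labelling rows and columns by the characters of $\tau_\mu$. Let $V=(\lambda,\mu)$ be nearby. In an eigenbasis of the Breuil--Kisin module over $R^V$, the \'etale $\varphi$-module has partial Frobenius matrices $\Phi_j=\mathsf A_jv^{\mu_j}$. Define $\mathbf a_j\in\Z_p^n$ by $\mathbf a_j=\mu_j+p\,\mathbf a_{j-1}$.
\begin{itemize}
\item[(K1)] The elementary divisors of $\mathsf A_j$ are bounded by $(v-\pi)^{\lambda_j}$. The matrix $\mathsf A_j(0)$ preserves a coordinate flag $\cF_j^0$, which is the same for all nearby types.
\item[(K2)] Modulo any bounded power of $p$, the matrix
\[
\Xi_j=(v-\pi)\big(v\mathsf A_j'\mathsf A_j^{-1}+\mathsf A_j\mathbf a_j\mathsf A_j^{-1}\big)
\]
is a power series in $v$. Its value at $0$ preserves $\cF^0_j$ and has diagonal $-\pi\mathbf a_j$. Its value at $\pi$ has the characteristic polynomial of $\pi\lambda_j$.
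\end{itemize}
Here (K2) is the approximation of the monodromy condition in \cite[Proposition 7.1.10]{MLM} and its proof. Its last assertion holds because the true connection has a simple pole at $\pi$ with exponents $\lambda_j$.

Next we choose coordinates which do not depend on $V$. Let $\cI$ be the product of the Iwahori groups of the flags $\cF_j^0$, and let $\cI_1$ be its pro-unipotent radical. Fix a residual eigenbasis for one nearby type with $R^V\ne0$, with matrices $\overline\Phi_j$. The translates of the big cell by cocharacters cover the affine Grassmannian. So there is a $\mu^0$ at bounded distance from $\mu$ such that
\[
\overline\Phi_jv^{-\mu_j^0}\in\GL_n(\F[\![v]\!])\cdot\ker\big(\GL_n(\F[v^{-1}])\to\GL_n(\F)\big).
\]

Call a basis of the $\varphi$-module of an Artinian lift \emph{good} if the matrices $(\Phi_jv^{-\mu^0_j})^{\pm1}$ have poles of order at most $N/4$. Two good bases differ by an element $(h_j)$ of $\cI$. Indeed, the pole order of $v^{\mu_j^0}\varphi(h_{j-1})v^{-\mu_j^0}$ exceeds that of $h_j$ by at most $N/2$. By genericity this excludes first any pole in the $h_j$, and then any constant term not preserving $\cF^0_j$. Changing a good basis by $\cI_1$ is equivalent to multiplying $(\Phi_j)$ on the left by $\cI_1$, by the contraction argument of \cite[Lemma 5.2.2]{MLM}.

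Consider the functor of lifts with a good basis lifting the fixed one, taken modulo $\cI_1$. By Schlessinger's criterion it is a torsor, under a formal torus of dimension $nf$, over a closed formal subscheme of $\operatorname{Spf}R$. This subscheme contains $\Spec R^V/\fm^k$ for all nearby $V$ and bounded $k$. Trivialize the torsor. Let $\tR$ and $\tR^V$ be obtained from $R$ and $R^V$ by adjoining its $nf$ variables.

On the torsor there is a unique factorization
\[
\Phi_jv^{-\mu_j^0}=k_jg_j,\qquad g_j=1+C_jv^{-1}+\cdots,
\]
with $k_j$ an invertible power series. Put $\cF_j=k_j(0)^{-1}\cF_j^0$.

Along a tangent vector fixing all $(g_j,\cF_j)$, the $\Phi_j$ vary only by diagonal matrices, up to $\cI_1$. Restriction to $G_{K_\infty}$ is injective on first order lifts, by genericity \cite[\S7.2]{MLM}. So such vectors form a space of dimension at most $nf+n^2$. Choose $nf+n^2$ functions $y$ separating them. Let $\mathbf x$ consist of $y$ and of local coordinates for the $(C_j,\cF_j)$. Lift all these functions to the maximal ideal of $\tR$.

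A \emph{family} is the set of nearby types with $\mu+w\lambda=\beta$, for a fixed refinement $w$ and a fixed $\beta$. Their weights lie in one component of $\cW$.

\begin{lemma}\label{surj}
Fix a family containing a type with nonzero deformation ring, and write $\ell=w\lambda$. There is a ring $S$ as in Theorem \ref{irred}, with $\mathsf O=\cO_\sharp$, such that $S[\![y]\!]$ is a quotient of $\Lambda[\![\mathbf x]\!]$ and the functions $\mathbf x$ define a surjection
\[
S[\![y]\!]/(T-\pi\ell)\longrightarrow\tR^V_\sharp
\]
for every $V$ in the family. Moreover, $\sum_i\beta_{j,i}=\sum_i\mu^0_{j,i}$ for each $j$.
\end{lemma}

\begin{proof}
Renumber the characters so that each $\ell_j$ is increasing, and drop the index $j$. Put
\[
\kappa=\mathbf a-\mu+\mu^0,\qquad\nu_i=(\mu^0-\beta)_{\le i}.
\]
Since $\mu=\beta-\ell$, the tuple $\kappa$ is an affine function of $T=\pi\ell$ with coefficients in $\Z_p$. It is congruent to $\mu^0$. So it defines an element of $\Lambda^n$ whose differences are not integers modulo $\fm_\Lambda$. The tuple $t=-\pi\mathbf a$ satisfies \eqref{tT}.

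Work in $\tR^V/\fm^k$. We have $\mathsf Av^{\mathbf a}=kgv^\kappa$, and therefore
\[
k^{-1}\Xi k-v(v-\pi)k^{-1}k'=(v-\pi)\big(vg'g^{-1}+g\kappa g^{-1}\big).
\]
The left side is a power series and the right side has degree at most one in $v$. So both equal $v\kappa+\Theta$, where $\Theta=[C,\kappa]-C-\pi\kappa$. Over $\Lambda$, the passage from $C$ to $\Theta$ is an invertible affine change of variables. The displayed equation determines $g$ recursively from $C$. So the functions $\mathbf x$ generate $\tR^V$.

By (K2), the pair $(\cF,\Theta)$ is a point of $\cM$, where $u$ is the position of the standard flag relative to $\cF^0$. Also $\Theta+\pi\kappa$ has the characteristic polynomial of $T$.

By (K1),
\[
P_i=(v-\pi)^{-\ell_{\le i}}\,k^{-1}\mathsf A\,(e_1\wedge\dots\wedge e_i)
\]
is a power series. It equals $v^{\nu_i}(1-\pi/v)^{-\ell_{\le i}}g(e_1\wedge\dots\wedge e_i)$. So it is a polynomial of degree $\nu_i$ with the required leading coefficient, and it satisfies \eqref{plu}. Finally $P_n$ is a unit, so $\nu_n=0$.
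\end{proof}

There are countably many families. By Theorem \ref{irred} we can choose $fd$ linear forms $z$ in the coordinates for $(C,\cF)$ such that every $S$ is finite over $\Lambda[\![z]\!]$. Put $A=\cO[\![z,y]\!]$. For each nearby $V$, the ring $\tR^V$ is then finite over $A$ with a bounded number of generators. It has the dimension of $A$ if nonzero. So each of its components surjects onto $\Spec A$.

Extend scalars of $M^{\mathrm u}$ from $R$ to $\tR$. By Lemma \ref{outer}, each of its Serre weights occurs in a nearby type. So by \S\ref{aux} it is finite projective over $(A\widehat\otimes R^p)[\![\Gamma_0]\!]$, and \S\ref{virt} applies to it. The variables of $R^p$ only multiply all supports by a polydisc, and we set them to zero. Call a component of a type \emph{automorphic} if it lies in the support of $M^{\mathrm u}$.

\begin{lemma}\label{newton}
Fix a bounded $h'$, a point of $\fA$, and the weight of a nearby refined type. The part of slope at most $h'$ in the overconvergent module of $M^{\mathrm u}$ at this point has bounded dimension.
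\end{lemma}

\begin{proof}
We may assume that $h'$ is an integer. Realize the analytic principal series as a Tate algebra on the unipotent radical. Decompose $M^{\mathrm u}$ into indecomposable projective modules for the Iwahori subgroup. This gives an orthonormal basis indexed by monomials, and $U_p$ is divisible by $p^e$ on the basis vectors of degree $e$.

A monomial of bounded degree contributes as many vectors as the $A$-rank of $M^{\mathrm u}(L)$, for a lattice $L$ in some nearby type $(\eta,\mu)$. This rank is at most that of $\tR^{(\eta,\mu)}$, so it is bounded. Thus the number $b$ of basis vectors of degree at most $h'$ is bounded. The $k$th coefficient of the Fredholm series has valuation at least $(h'+1)(k-b)$. So at most $(h'+1)b$ eigenvalues have slope at most $h'$.
\end{proof}

\subsection{Traces of $U_p$}

Put $\Lambda'=\Lambda[\![z,y]\!]$. We evaluate its elements at the \emph{integral points} $T=\pi\ell$, $(z,y)=\pi a$, where $\ell$ and $a$ are tuples of integers independent of the index. Let $0\neq\Delta\in\Lambda'$. Then $\Delta(\pi\ell,\pi a)$ is a restricted power series in $(\ell,a)$. So its valuation is finite and constant outside the zero set of a nonzero polynomial over the residue field. That field has characteristic zero, so the complement contains points with $\ell=w\lambda$ and $\gap(\lambda)$ arbitrarily large.

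\begin{prop}\label{key}
Fix a family with refinement $w$, and finitely many automorphic components $Y$ of types in it. The family contains types $V_1$, of arbitrarily large gap, such that $R^{V_1}\neq0$ and $X(Y_1,w)=X(Y,w)$ for all these $Y$ and all components $Y_1$ of $V_1$.
\end{prop}

\begin{proof}
Let $X$ be the product of $X(Y,w)$ with the polydisc of the $nf$ extra variables. A nearby type has a bounded number of components. So after an extension of $\cO$ of bounded degree, $Y$ and hence $X$ are defined over $\cO[1/p]$.

By Proposition \ref{const}, $X$ is a component of the eigenvariety of $M^{\mathrm u}$. Its parts of bounded slope are locally finite over $\fA\times\cW_0$, where $\cW_0$ is the component of $\cW$ attached to the family. For $k\ge1$ and a polynomial $\phi$ in $\mathbf x$, put
\[
\Tr_k(\phi)=\sum_x\alpha(x)^k\phi(x).
\]
The sum runs over a fibre of $X\to\fA\times\cW_0$, with local degrees as multiplicities. It converges locally uniformly and is bounded by one. So $\Tr_k(\phi)$ is a power series over $\cO$.

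The cataproduct of the Iwasawa algebra of $\cW_0$ is $\Lambda$, with the weight of $(\lambda,\beta-w\lambda)$ at $T=\pi w\lambda$. To see this, take logarithms of topological generators, which is possible over $\cO_\sharp$. Passing to the limit and extending linearly, we obtain $\Lambda'$-linear maps $\Tr_k:\Lambda'[\mathbf x]\to\Lambda'$.

\emph{Step 1: $\Tr_k$ factors through $S[\![y]\!]$.} Let $\phi$ map to zero in $S[\![y]\!]$. Consider an integral point, belonging to a type $V_1$ of weight $\lambda$. A point of $X$ above it of slope less than $\gap(\lambda)$ is classical by \eqref{bgg}, so it is a point of $\tR^{V_1}$. By Lemma \ref{surj}, the valuation of $\phi$ at such points exceeds every bound. The other points contribute terms of valuation at least $\gap(\lambda)$. So $\Tr_k(\phi)$ has valuation at least $\gap(\lambda)$ at every integral point, and is therefore zero.

\emph{Step 2: some $\Tr_k$ is nonzero.} Take the weight of $Y$ and the origin of $\fA$. The component $Y$ has a point there, and its slope is bounded by weak admissibility. Let $h_0$ be the least slope in this fibre of $X$. Let $b$ be the number of points of slope $h_0$, counted with multiplicity. By Lemma \ref{newton}, $b$ is bounded, so $b<p$. By Newton's identities, the first $b$ power sums of $b$ nonzero elements of $\overline\F_p$ cannot all vanish. So for some $k\le b$ the value of $\Tr_k(1)$ at this point has valuation $kh_0$, which is bounded. Fix this $k$.

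\emph{Step 3: counting points.} By Steps 1 and 2, the finite algebra $S[\![y]\!]\otimes_{\Lambda'}\Frac\Lambda'$ is nonzero. By Theorem \ref{irred} it is a field. Let $m$ be its degree, and let $\phi_1,\dots,\phi_m$ be monomials forming a basis. A nonzero linear form on a field defines a nondegenerate pairing. Hence
\[
\Delta=\det\big(\Tr_k(\phi_i\phi_{i'})\big)\neq0 .
\]
Choose $0\ne\Delta'\in\Lambda'$ with $\Delta'S[\![y]\!]\subset\sum\Lambda'\phi_i$. Choose an integral point, belonging to a type $V_1$ of weight $\lambda$, at which $\operatorname{val}(\Delta\Delta')<\gap(\lambda)$. One point can serve for all the given $Y$, and its gap can be arbitrarily large.

Discarding the points of slope at least $\gap(\lambda)$ changes the matrix of traces by terms of valuation at least $\gap(\lambda)$. So its determinant stays nonzero. Each remaining point contributes a matrix of rank at most one. Hence the fibre of $X$ contains at least $m$ distinct points of $\tR^{V_1}$, all of slope less than $\gap(\lambda)$.

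On the other hand, Lemma \ref{surj} and the choice of $\Delta'$ show that the fibre of $\tR^{V_1}$ over this point of $\fA$ has rank at most $m$. So these $m$ points exhaust it, and every component $Y_1$ of $V_1$ contains one of them. Such a point is noncritical, since its slope is less than the gap. So it lies on a unique component of $X_\tri$. Therefore $X(Y_1,w)=X(Y,w)$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

For $V=(\lambda,\mu)$, let $\Sigma(V)$ be the multiset of elements $\mu+\xi$, where $\xi$ runs over the weights of $W(\lambda-\eta)$. In the Grothendieck group, $[\overline V]=\sum_{\mu'\in\Sigma(V)}[\overline\sigma(\tau_{\mu'})]$. Feng and Le Hung \cite{FLH} prove that, for tame types which are sufficiently generic relative to $\lambda$, the cycle of $R^V/\varpi$ is a linear function of $[\overline V]$. So for nearby $V$,
\begin{equation}\label{rank}
\operatorname{rank}_A\tR^V=\sum_{\mu'\in\Sigma(V)}\operatorname{rank}_A\tR^{(\eta,\mu')}.
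\end{equation}
The ranks of $M^{\mathrm u}$ satisfy the same identity, by exactness. They are at most the ranks of the rings. Equality holds exactly when every component is automorphic, and then we call the type \emph{full}. Thus $V$ is full if and only if $(\eta,\mu')$ is full for all $\mu'\in\Sigma(V)$. Note also that
\begin{equation}\label{grow}
\Sigma(\lambda,\mu)\subset\Sigma(\lambda+\gamma,\mu-w\gamma)\qquad\text{for dominant }\gamma .
\end{equation}

We first show that every nearby type $V$ is full. We may assume $R^V\ne0$. By Lemma \ref{outer}, some nearby $(\eta,\mu')$ has an automorphic component. The coordinate sums agree by Lemma \ref{surj}, so there is a nearby $V_0$ with $\Sigma(V_0)\supset\Sigma(V)\cup\{\mu'\}$. Then $V_0$ has an automorphic component. By Propositions \ref{key} and \ref{const}, a family containing $V_0$ contains a full type $V_1$ of large gap. By \eqref{grow} we have $\Sigma(V)\subset\Sigma(V_1)$. So $V$ is full.

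Proposition \ref{key} now shows that all components of the types in one family are linked.

Finally let $V,V'$ be the types of our counterexample, and let $c\in S_n$ be an $n$-cycle. By Lemma \ref{surj}, the element $(\mu'+\lambda')-(\mu+\lambda)$ lies in the root lattice, which is $(1-c)\mathbb X$. Write it as $(1-c)(\gamma-\gamma')$ with $\gamma,\gamma'$ dominant. Consider the types
\[
V,\qquad(\lambda+\gamma,\mu-c\gamma),\qquad(\lambda'+\gamma',\mu'-c\gamma'),\qquad V'.
\]
Their deformation rings are nonzero by \eqref{rank} and \eqref{grow}. Consecutive ones lie in a common family, with refinements $c$, $1$, $c$ respectively. So all components of $V$ and $V'$ are linked, which is a contradiction. \qed

\section{The main results}\label{s5}

\subsection{Constancy of multiplicities}

We again allow $K$ to be a product of fields.

\begin{thm}\label{axiom}
Let $V,V'$ satisfy the hypotheses of Theorem \ref{local} on each factor of $K$. For any virtual patched module and any $Y^p$, the multiplicity $r(Y,Y^p)$ is the same for all components $Y$ of $V$ and $V'$.
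\end{thm}

\begin{proof}
Apply Theorem \ref{local} one factor at a time, and then Proposition \ref{const}.
\end{proof}

\subsection{Patching}

Let $F,\Pi,\rbar$ be as in Theorem \ref{main}. Put $K=F\otimes\Q_p$, $\rhobar=\rbar_p$ and $\ell_0=n[F^+:\Q]-1$. Fix a neat level away from $p$ at which $\Pi$ has fixed vectors. We impose no deformation condition at the bad places away from $p$. The lifting rings there are reduced, flat and equidimensional \cite{Sho}. Let $R^p$ be their completed tensor product with the patching variables adjoined.

We patch completed homology as in \cite{GN}, carrying along the nilpotent ideals of bounded exponent as in \cite[\S6]{ACC}. This gives a power series ring $S_\infty$, a perfect complex $C$ of $S_\infty[\![\Gamma_0]\!]$-modules, a commutative $S_\infty$-algebra $\mathbb T$ of endomorphisms of $C$ in the derived category, and a surjection $R_\infty\to\mathbb T/J$ with $J$ nilpotent. The group $\Gamma$ acts on $H_*(C)$, commuting with $\mathbb T$. Write $C(L)$ for the derived tensor product of $C$ with a representation $L$ of $\Gamma_0$, normalized as in \cite{LLH}. Then:
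\begin{itemize}
\item[(P1)] The complex $C(L)\otimes^{\mathbf L}_{S_\infty}\cO$ computes the $\rbar$-part of the homology with coefficients in $L$. In particular, $C(\sigma)\neq0$ implies $\sigma\in W(\rbar)$.
\item[(P2)] Let $L$ be a lattice in $W(\lambda-\eta)\otimes\sigma(\tau)$, where $\tau$ is tame with distinct characters. Then $C(L)$ is supported on $R^{\lambda,\tau}\widehat\otimes R^p$, which has dimension $\dim S_\infty-\ell_0$ if nonzero. After inverting $p$, the Hecke algebra of the type acts on the homology through local Langlands, up to nilpotents.
\end{itemize}
Property (P2) is the patched form of Hevesi's local-global compatibility theorem \cite{Hev}.

A constituent $\sigma$ of $L/\varpi$ is a quotient $L'/L''$ of two lattices in the same representation. So (P2) gives
\begin{equation}\label{supp}
\operatorname{Supp}C(\sigma)\subset\Spec(R^{\lambda,\tau}\widehat\otimes R^p)/\varpi .
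\end{equation}

\begin{lemma}\label{isvirt}
There is a virtual patched module whose cycle $Z(V)$ is the alternating sum of the top-dimensional cycles of the modules $H_k(C(L))[1/p]$, for any lattice $L$ in a type $V$. For the type $V$ of $\Pi$ we have $Z(V)\ne0$.
\end{lemma}

\begin{proof}
Every Serre weight occurs in some type. By \eqref{supp} and Noether normalization, there is a power series subring $A\subset S_\infty$ of dimension $\dim S_\infty-\ell_0$ over which all $H_*(C(\sigma))$ are finite. Let $\Gamma_1$ be the first congruence subgroup of $\Gamma_0$. A minimal resolution of $C$ over the Noetherian local ring $A[\![\Gamma_1]\!]$ then has terms of finite rank. So each $H_k(C)$ is finitely generated over $A[\![\Gamma_0]\!]$.

Lift $A\to\mathbb T/J$ to $R_\infty$, and put
\[
M=\sum_{k,e}(-1)^k\big[J^eH_k(C)/J^{e+1}H_k(C)\big].
\]
The first claim follows from additivity of lengths and (P2).

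After inverting $p$, the homology in (P1) is nonzero for the type of $\Pi$. It lies in $\ell_0+1$ consecutive degrees \cite[\S2.4]{ACC}. Localize $C(L)$ at the augmentation ideal of $S_\infty$. By (P2) and \cite[Lemma 6.2]{CG}, the localization has homology in a single degree, of codimension exactly $\ell_0$. A component of its support has nonzero multiplicity in $Z(V)$.
\end{proof}

\subsection{Global results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma\in W^g(\rhobar)$. For large $N$ the representation $\rhobar$ is generic, so $\sigma$ is generic and lies in $W^?(\rhobar^{\mathrm{ss}})$ \cite[\S7.4]{MLM}. By Lemma \ref{outer}, $\sigma$ is an outer constituent of a type $V'=(\eta,\mu')$ at bounded distance from the type of $\Pi$. Take $N$ large enough for Theorem \ref{local} to apply at this distance.

Let $L\subset V'$ be a lattice. By Lemma \ref{isvirt} and Theorem \ref{axiom}, there is a $Y^p$ such that the support of $C(L)$ contains $Y\times Y^p$ for every component $Y$ of $V'$.

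For a generic tame type $\tau$, the reduced special fibre of the potentially crystalline stack of type $(\eta,\tau)$ is the union of the $\mathcal C_{\sigma'}$, with $\sigma'$ running over the constituents of $\overline\sigma(\tau)$ \cite[Theorem 7.4.2]{MLM}. So $\Spec R^{V'}/\varpi$ has a generic point lying over the generic point of $\mathcal C_\sigma$. By Nakayama's lemma, some point $\mathfrak q$ above it lies in the support of $C(L/\varpi)$. Hence $\mathfrak q$ lies in the support of $C(\sigma')$ for some constituent $\sigma'$ of $L/\varpi$.

By \eqref{supp} and the same theorem of \cite{MLM}, every generic tame type containing $\sigma'$ also contains $\sigma$. In other words, $\sigma'$ covers $\sigma$. An outer constituent of a type is covered by no other constituent of that type \cite[\S2.3]{MLM}. So $\sigma'=\sigma$. Thus $C(\sigma)\neq0$, and $\sigma\in W(\rbar)$ by (P1).
\end{proof}

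\begin{proof}[Proof of Corollary \ref{tame}]
If $\rbar_p$ is tame, its extremal weights are geometric \cite[\S3.10]{OBW}, and Theorem \ref{main} applies.

Conversely, suppose that $\sigma,\sigma'\in W(\rbar)$, and patch at a level where both occur. By \eqref{supp}, $\rbar_p$ has lifts of the two types which exhibit $\sigma$ and $\sigma'$ as extremal weights of $\rbar_p^{\,\mathrm{ss}}$. By semicontinuity \cite[\S3.3]{OBW}, its shapes for these types are the same two opposite translations as those of $\rbar_p^{\,\mathrm{ss}}$. The proof of \cite[Proposition 3.7.3]{OBW} then shows that $\rbar_p$ is semisimple.
\end{proof}

\end{document}
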